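\documentclass[11pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Solution-free sets beyond the Behrend barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every sufficiently large fixed $m$, a subset of $\{1,\dots,N\}$ in which an average of $m$ elements equals an average of $m+1$ elements only trivially has density $O(\exp(-c(\log N)^{1/2+1/4000}))$. So there are equations of genus one whose solution-free sets are all much smaller than Behrend's. The same bound holds for every translation-invariant equation whose coefficients are each repeated sufficiently often, and for the corresponding sums of binary quadratic forms.
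\end{abstract}
\maketitle

\section{Introduction}

How dense can a set be if it contains only trivial solutions to a translation-invariant equation? For sums of binary forms, Prendiville \cite{prendiville} showed that the density in a box of side $N$ is at most a negative power of $\log\log N$, and his result was extended in \cite{ppw, henriot}. The model for such work is the linear equation
\begin{equation}\label{linear}
c_1x_1+\dots+c_sx_s=0,\qquad c_i\in\Z\setminus\{0\},\quad c_1+\dots+c_s=0 .
\end{equation}
Here one has density bounds of the shape $\exp(-(\log N)^{\theta})$, by work of Schoen and Sisask \cite{ss}, Kelley and Meka \cite{km}, Raghavan \cite{raghavan3} and others. These arguments apply equally to \emph{convex} equations, in which one coefficient has the opposite sign to all the rest. For convex equations Behrend's construction \cite{behrend} gives solution-free sets of density $\exp(-O(\sqrt{\log N}))$, so no such argument can reach $\theta>1/2$.

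\begin{definition}
The equation \eqref{linear} has \emph{genus one} if no non-empty proper subcollection of its coefficients sums to zero. Its trivial solutions are then the constant ones.
\end{definition}

Ruzsa \cite{ruzsa} obtained a power saving for every equation not of genus one, and asked whether each equation of genus one admits solution-free sets of size $N^{1-o(1)}$. This is known only for convex equations; see \cite{ghim, gsw, hs} for recent work. As far as we know, it has remained possible that sets of Behrend's size exist for every equation of genus one. We show that they do not. Write $[N]=\{1,\dots,N\}$.

\begin{theorem}\label{main}
There are absolute constants $m_0$ and $c>0$ with the following property. Suppose that each value occurring among the coefficients of \eqref{linear} occurs at least $m_0$ times. If $A\subset[N]$ contains only constant solutions to \eqref{linear}, then
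\[
|A|\ll N\exp\bigl(-c(\log N)^{\frac12+\frac1{4000}}\bigr).
\]
In particular this holds, for each $m\geq m_0$, for the genus one equation
\[
(m+1)(x_1+\dots+x_m)=m(y_1+\dots+y_{m+1}).
\]
\end{theorem}

For quadratic forms the same saving holds in the setting of \cite{prendiville}, where a solution counts as trivial if its points are collinear.

\begin{theorem}\label{forms}
Let $F\in\Z[x,y]$ be a quadratic form of non-zero discriminant. Suppose that $c_1+\dots+c_s=0$ and that each value among the $c_i$ occurs at least $3m_0$ times. If every solution of $c_1F(\mathbf x_1)+\dots+c_sF(\mathbf x_s)=0$ in $A\subset[N]^2$ is collinear, then
\[
|A|\ll_F N^2\exp\bigl(-c(\log N)^{\frac12+\frac1{4000}}\bigr).
\]
\end{theorem}

Both results follow from the existence of a single point which is, in many ways, an average of every large length.

\begin{theorem}\label{centre}
There are absolute constants $m_0$ and $C$ with the following property. If $L\geq1$ and $A\subset[N]$ has $|A|\geq e^{-L}N$, then there is an integer $z$ such that, for every $m\geq m_0$, at least $N\exp(-CL^{2-1/1000})$ elements of $A$ occur in some representation
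\[
mz=a_1+\dots+a_m\qquad(a_i\in A).
\]
\end{theorem}

\begin{remark}
By Behrend's example one cannot insist that $z\in A$. We have not optimised the exponents. Theorem \ref{main} restricts the $o(1)$ in Ruzsa's question but does not answer it, and we make no claim about forms of degree three or more.
\end{remark}

Even an ideal density increment argument shrinks a Bohr set of rank about $L$ about $L$ times, and so needs $\log N\geq L^2$. We shrink in all directions only when this gains a factor $e^t$ in density, with $t$ a small power of $L$. We must then solve the equation in a set whose local density still fluctuates by a factor $e^t$. Such a set may be an intersection of $t$ spherical shells, and averages of $m$ and of $m+1$ independent elements then have nearly disjoint distributions. We therefore choose the summands dependently.

In \S\ref{s:bog} we prove a local Bogolyubov lemma with almost linear rank. In \S\ref{s:gauss} we show how a Gaussian vector can absorb a subgaussian error while hardly changing a given polynomial. This draws on the solution of Talagrand's convexity problem by Hua, Song and Tudose \cite{hst}, and on \cite{song, vh}. In \S\ref{s:frame} the density increment is carried out as a single minimisation, and \S\ref{s:proof} contains the proofs of the theorems.

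\subsection{Notation}
Throughout, $L$ is large, and \emph{with high probability} means with probability $1-o(1)$ as $L\to\infty$. We write $H$ for entropy, $I$ for mutual information, $\KL$ for relative entropy and $W_2$ for the quadratic transport distance. We often use the Gibbs inequality
\begin{equation}\label{gibbs}
\E_\mu f\leq\KL(\mu\|\nu)+\log\E_\nu e^f,
\end{equation}
and its consequence $\mu(E)\log(1/\nu(E))\leq\KL(\mu\|\nu)+1$. The standard Gaussian measure is $\gamma$, and $G$, with or without decoration, is a vector with this law. Talagrand's inequality \cite{talagrand} states that $W_2(\rho,\gamma)^2\leq2\KL(\rho\|\gamma)$. The $k$-fold sumset of $S$ is $kS$.

\section{A Local Bogolyubov Lemma}\label{s:bog}

Let $\Lambda$ be a lattice in a Euclidean space of dimension $d\leq L^2$. A \emph{character} is a homomorphism $\Lambda\to\R/\Z$. For a finite set $\Gamma$ of characters put
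\[
\|x\|_\Gamma=|x|+\sum_{\chi\in\Gamma}\|\chi(x)\|_{\R/\Z},\qquad B(\Gamma,r)=\{x\in\Lambda:\|x\|_\Gamma\leq r\}.
\]
A probability measure $\nu$ on $\Lambda$ is \emph{$\sigma$-smooth} for $\Gamma$ if $\nu(x+h)\leq e^{\|h\|_\Gamma/\sigma}\nu(x)$ for all $x$ and $h$.

\begin{proposition}\label{bog}
For each $\eps\in(0,1/2)$ there are integers $k,C\geq2$ such that the following holds for large $L$. Let $0<\sigma\leq1$ and $1\leq u\leq L^2$. Let $\nu$ be $\sigma$-smooth for the empty set, and let $\nu(S)\geq e^{-u}$. Then $kS$ contains a translate of $B(\Gamma,\sigma L^{-C})$ for some $\Gamma$ with $|\Gamma|\leq uL^\eps$.
\end{proposition}

For comparison, a set $S$ of density $e^{-u}$ in a finite abelian group has a Bohr set of rank $O(u^4)$ in $2S-2S$ by Sanders \cite{sanders}, and this has been improved by Fei \cite{fei}. In vector spaces codimension $O(u^2)$ is known with more summands \cite{hkl, prs}. Raghavan \cite{raghavanF} has an almost linear bound for covering in place of containment. Our proof uses the sampling idea of Croot and Sisask \cite{cs}, the sifting of \cite{km}, and Chang's lemma \cite{chang} in the local form of \cite{sanders}.

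In this section implied constants may depend on $\eps$. Fix $\Gamma$ with $|\Gamma|\leq L^3$ and write $\|x\|=\|x\|_\Gamma$. Let $\nu_\sigma$ be the probability measure proportional to $e^{-\|x\|/\sigma}$. Lifting to $\R^d\times\R^\Gamma$ and comparing volumes gives $|B(\Gamma,2r)|\leq5^{d+|\Gamma|}|B(\Gamma,r)|$. Hence $\nu_\sigma$ gives mass $1-o(1)$ to $B(\Gamma,\sigma L^4)$. Let $V_\sigma$ be $\nu_\sigma$ conditioned on this ball.

Here a \emph{law} is a finitely supported probability measure on $\Lambda$, and $f,g$ are non-zero, non-negative, finitely supported functions. For laws $T$ and $P$ put
\begin{gather*}
D_\sigma(T)=\inf\{\KL(T\|\nu):\nu\text{ is $\sigma$-smooth}\},\\
R(T;P)=H(T*P)-H(T),\qquad \cE(g,T)=\log\frac{\|g\|_2^2}{\|g*T\|_2^2}.
\end{gather*}
Call $T$ \emph{$U$-dense at scale $\sigma$} if $T\leq e^U\nu$ for some $\sigma$-smooth $\nu$. The functional $D_\sigma$ is convex and does not increase under convolution. Conditioning on a variable increases it on average by at most the mutual information. Also $R(T*T';P)\leq R(T;P)$. Fix $\sigma$ and put $\sigma'=\sigma L^{-5}$.

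\begin{lemma}\label{local}
\begin{enumerate}[(i)]
\item If $\supp P$ has diameter at most $\sigma$, then $R(T;P)\leq D_\sigma(T)-D_\sigma(T*P)+1$.
\item Every law $P$ is a mixture of laws $P'$ whose supports have diameter at most $\sigma$, with $\E D_{\sigma'}(P')\leq D_{\sigma/2}(P)+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), translate $P$ so that $0\in\supp P$. Convolving $T$ with $P$ then changes the mean of $\log\nu$ by at most $1$, for any $\sigma$-smooth $\nu$. For (ii), take independent $h\sim P$ and $v\sim V_{\sigma'}$, and condition $h$ on $y=h+v$. The mean relative entropy of the result with respect to $\nu_{\sigma'}(y-\cdot)$ is $R(P;V_{\sigma'})+o(1)$. Now apply (i) at scale $\sigma/2$.
\end{proof}

Given $g$, a number $\lambda\geq1$ and a law $P$, put $w(z)=\|g\|_2^{-2}\sum_xg(x)g(x+z)$ and
\begin{gather*}
c(T)=D_\sigma(T)+R(T;P),\qquad c^*(T)=\sup_{T_1}\bigl(c(T_1)-2\KL(T_1\|T)\bigr)\geq c(T),\\
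\Phi(P)=\inf_{T,T'}\bigl(-\lambda\,\E\log w(x-x')+c(T)+c(T')\bigr),
\end{gather*}
where $x\sim T$ and $x'\sim T'$ are independent. Let $\Phi_0$ be the value of $\Phi$ at a point mass. By the inequalities of Jensen and Cauchy--Schwarz,
\begin{equation}\label{cs}
-\E\log w(x-x')\geq\bar\cE:=\tfrac12\bigl(\cE(g,T)+\cE(g,T')\bigr).
\end{equation}

\begin{lemma}\label{sift}
\begin{enumerate}[(i)]
\item For every law $T$ we have $\Phi(P)\leq(\lambda+4)\cE(g,T)+2c^*(T)$. If $T$ is $U$-dense at scale $\sigma$, then $\Phi_0\leq(\lambda+2)\cE(g,T)+2U$.
\item There are laws $T,T'$ with
\[
-\lambda\,\E\log w(x-x')+c^*(T)+c^*(T')\leq\Phi(P)+O\bigl(\log(2+\Phi(P))\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $T_y(x)=T(x)g(y-x)/(g*T)(y)$. Choose $y$ with probability proportional to $(g*T)(y)^2$, and then $x,x'$ independently from $T_y$. The pair has law $T(x)T(x')w(x-x')e^{\cE(g,T)}$, whose relative entropy with respect to $T\otimes T$ is non-negative. So $-\E\log w(x-x')\leq\cE(g,T)$. By Jensen's inequality,
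\[
\E\,\KL(T_y\|T)\leq\log\E\frac{g(y-x)}{(g*T)(y)}=\cE(g,T).
\]
Both claims follow on using $(T_y,T_y)$ as a competitor.

(ii) It suffices to write any $T$ as a mixture of laws on which $c^*$ has mean at most $c(T)+O(\log(2+c(T)))$. Choose a $\sigma$-smooth $\nu$ with $\KL(T\|\nu)\leq D_\sigma(T)+1$, and put
\[
\phi(x)=\log\frac{T(x)}{\nu(x)}+\E_{h\sim P}\log\frac{T(x)}{(T*P)(x+h)}.
\]
Entropy is at most cross-entropy, so $c(T_1)\leq\E_{T_1}\phi+2\KL(T_1\|T)$ for all $T_1$. Each summand $\phi_i$ of $\phi$ has $\E_Te^{-\phi_i}\leq1$, and $\E_T\phi\leq c(T)+1$. Thus $\E_T|\phi|\ll c(T)+1$, and $\lfloor\phi\rfloor$ has entropy $O(\log(2+c(T)))$. If $\lfloor\phi\rfloor=l$ has probability $p_l$, then $T$ conditioned on this event has $c^*\leq l+1+2\log(1/p_l)$. Average over $l$.
\end{proof}

In the next two lemmas we assume that $\lambda\log L\leq B\leq L^{O(1)}$.

\begin{lemma}\label{pin}
Suppose that $\Phi(P)\ll B$ and $\Phi(P)-\Phi_0\ll s$, where $s\geq\log L$. For each integer $n\geq1$ there are laws $T$ and $P'$, with $T$ supported on a translate of $\supp g-\supp g$, such that
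\[
\cE(g,T)\ll B/\lambda,\qquad\cE(g*T,P')\ll B/\lambda^2+s/n,\qquad D_{\sigma'}(P')\ll U:=D_{\sigma'}(P)+ns.
\]
If $s\geq n$, we may take $P'$ to be $O(U)$-dense at scale $\sigma'$.
\end{lemma}

\begin{proof}
Take $T,T'$ from Lemma \ref{sift}(ii). The claim on the support holds because $\E\log w(x-x')$ is finite. By \eqref{cs} we have $\bar\cE\ll B/\lambda$, and the definition of $\Phi_0$ gives $R(T;P)+R(T';P)\ll s$. Averaging Lemma \ref{sift}(i) over $T$ and $T'$ shows that \eqref{cs} is almost an equality:
\begin{equation}\label{flat}
-\E\log w(x-x')\leq\bar\cE+O(B/\lambda^2).
\end{equation}

Take independent $h\sim P$, $x'\sim T'$ and $x_1,\dots,x_n\sim T$, and put $y_i=x_i+h$. By the chain rule and data processing,
\[
\sum_{i\leq n}I(x'+h;y_i\mid y_1,\dots,y_{i-1})\leq R(T';P),\qquad I(h;y_1,\dots,y_n)\leq nR(T;P).
\]
So for some $i$ and some value of $(y_1,\dots,y_{i-1})$, the conditional law $P'$ of $h$ has $D_{\sigma'}(P')\ll U$ and
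\[
J:=I(x+h;x'+h)\ll s/n\qquad(x\sim T,\ x'\sim T',\ h\sim P').
\]
If $s\geq n$, choose a $\sigma'$-smooth $\nu$ with $\KL(P'\|\nu)\ll U$, and condition $P'$ on an event of probability at least $1/2$ on which $\log(P'/\nu)\ll U$. This makes $P'$ dense and replaces $J$ by at most $2J+2$.

Let $h'$ be an independent copy of $h$. By \eqref{gibbs} and Cauchy--Schwarz,
\[
\E\log w(x-x')\leq J+\log\E\,w(x+h-x'-h')\leq J-\bar\cE-\tfrac12\cE(g*T,P').
\]
Comparison with \eqref{flat} completes the proof.
\end{proof}

The hypothesis of Lemma \ref{pin} concerns $R$, while its conclusion concerns $\cE$. The next lemma lets us pass back.

\begin{lemma}\label{back}
Let $g=f*P$, where $P$ is $U$-dense at scale $\sigma$ and $\cE(f,P)\ll r$. Suppose that $\Phi_0\ll B$, and that $\cE(g*T,P)\ll r$ whenever $\cE(g,T)\ll B/\lambda$. Then there is a law $P'$ with
\[
D_{\sigma'}(P')\ll U+r+B/\lambda,\qquad\Phi(P')-\Phi_0\ll\lambda r+B/\lambda.
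\]
\end{lemma}

\begin{proof}
Normalise so that $\|f\|_2=1$. Lemma \ref{sift}(ii), applied with $c=D_\sigma$, and \eqref{cs} give a law $T$ with $\lambda\cE(g,T)+2c^*(T)\leq\Phi_0+O(\log L)$. Put $Z=\|g*T*P\|_2^2$, so that $\log(1/Z)\ll r+B/\lambda$. Choose $(x,x',y,y',h_1,\dots,h_4)$, subject to $y+h_1+h_2=y'+h_3+h_4$, with probability
\[
Z^{-1}T(x)f(y-x)\,T(x')f(y'-x')\,P(h_1)P(h_2)P(h_3)P(h_4).
\]
The law of $(x,x',h_1,h_3)$ is the product law tilted by $w(x+h_1-x'-h_3)$. As in Lemma \ref{sift}(i), it follows that
\begin{equation}\label{level}
-\E\log w(x+h_1-x'-h_3)\leq\cE(g,T)+O(r).
\end{equation}
Put $b=h_1+h_2$ and $\omega=(y,y',b,h_3)$. Given $\omega$, the variables $x,x',h_1$ are independent. Call their laws $T_1,T_2,P_b$. Since $P_b(h)$ is proportional to $P(h)P(b-h)$, the reflection of $P_b$ is a translate of $P_b$.

The pair $(x,y)$ has law $Z^{-1}T(x)f(y-x)\psi(y)$ for some $\psi\geq0$ with $\|\psi\|_2\leq1$. So $f(y-x)/\psi(y)$ and $\psi(y)/(f*T)(y)$ each have mean at most $1/Z$. Hence $\E\,\KL(T_1\|T)\leq2\log(1/Z)$, and likewise for $T_2$.

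Next let $P\leq e^U\nu$ with $\nu$ a $\sigma$-smooth measure. The measure proportional to $\nu(h)\nu(b-h)$ is $\sigma/2$-smooth, so
\[
D_{\sigma/2}(P_b)\leq2U+\log\frac{(\nu*\nu)(b)}{(P*P)(b)}.
\]
The law of $b$ is at most $(P*P)/Z$, and therefore $\E D_{\sigma/2}(P_b)\leq2U+\log(1/Z)$.

Define
\[
s(\omega)=-\lambda\,\E[\log w(x+h_1-x'-h_3)\mid\omega]+D_\sigma(T_1)+D_\sigma(T_2)-\Phi_0 .
\]
By \eqref{level} and the choice of $T$, we have $\E s(\omega)\ll\lambda r+B/\lambda$. We may attach $h_1-h_3$ to either $x$ or $x'$ to obtain a competitor for $\Phi_0$. Using the symmetry of $P_b$, we get
\[
0\leq D_\sigma(T_i)-D_\sigma(T_i*P_b)\leq s(\omega)\qquad(i=1,2).
\]
Split $P_b$ into laws $P'$ by Lemma \ref{local}(ii). Convexity and Lemma \ref{local}(i) show that $R(T_i;P')$ has conditional mean at most $s(\omega)+1$. A translate of $T_1*P_b$, paired with $T_2$, shows that
\[
\Phi(P')\leq\Phi_0+s(\omega)+R(T_1;P')+R(T_2;P').
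\]
Markov's inequality now supplies suitable $\omega$ and $P'$.
\end{proof}

\begin{lemma}\label{chang}
Let $D_\sigma(P)\leq U$, where $1\leq U\leq L^3$, and fix $\eta>0$. There is a set $\Gamma'$ of $O_\eta(U)$ characters such that $\|\chi(h)\|_{\R/\Z}\leq1/L$ whenever $|\widehat P(\chi)|\geq\eta$ and $h\in B(\Gamma\cup\Gamma',\sigma L^{-5})$.
\end{lemma}

\begin{proof}
Take a $\sigma$-smooth $\nu$ with $\KL(P\|\nu)\leq2U$, and put $n=\lceil8U/\eta^2\rceil$. For a set $\Gamma'$ of characters with $|\widehat P|\geq\eta$, consider the products
\[
\Pi=\prod_{\chi\in\Gamma'}\bigl(1+\mathrm{Re}\,\omega_\chi e^{2\pi i\chi}\bigr)\qquad(|\omega_\chi|\leq1).
\]
Call $\Gamma'$ good if every such product has $\E_\nu\Pi\leq1+|\Gamma'|/n$. We have $e^{\eta y}\leq e^{\eta^2/2}(1+y\tanh\eta)$ for $|y|\leq1$. So by \eqref{gibbs} a good set of size $n$ would give $\eta^2n\leq2U+\eta^2n/2+\log2$, which is false.

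Adding characters one at a time, we therefore reach a good set $\Gamma'$, of size less than $n$, which cannot be extended. If $|\widehat P(\chi)|\geq\eta$ and $\chi\notin\Gamma'$, then some $\Pi$ has $|\E_\nu\Pi e^{2\pi i\chi}|\geq1/n$. Changing one factor at a time, we see that translation by $h$ moves $\Pi\nu$ by $O(\|h\|_{\Gamma\cup\Gamma'}/\sigma)$ in $\ell^1$. Hence $|1-e^{2\pi i\chi(h)}|\ll nL^{-5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bog}]
Choose $b\sim\nu*\nu$. The $\sigma/2$-smooth measure proportional to $\nu(x)\nu(b-x)$ gives $S\cap(b-S)$ mean mass $\nu(S)^2$. So, after changing $u$ and $\sigma$ by constant factors, we may assume that $S$ is finite and that $-S$ is a translate of $S$.

Let $K=\lceil L^{\eps'}\rceil$, with $\eps'$ small in terms of $\eps$. Suppose that $\nu(S)\geq\exp(-O(K^j))$, where $\nu$ is smooth for $\Gamma$ and $5\leq j\ll1/\eps'$. We shall add $O(K^{j+O(\log j)})$ characters to $\Gamma$, the constant in the exponent being absolute, and divide the scale by $L^{O(1)}$. We claim that this can be done so that some smooth measure gives $3S$ mass at least $\exp(-O(K^{j-1}))$ if $j\geq6$, and at least $0.9$ if $j=5$.

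The proposition follows by iterating the claim $O(1)$ times. Indeed, if a $\sigma$-smooth measure gives $S'$ mass at least $0.9$, then $S'-S'\supset B(\Gamma,\sigma/10)$. Also $K^{O(\log(1/\eps'))}\leq L^{\eps/2}$ when $\eps'$ is small.

\emph{The first step.} Put $g_0=1_S\sqrt\nu$, and let $\sigma$ now denote $L^{-5}$ times the scale of $\nu$. Pairing $g_0*V_\sigma$ with $\sqrt\nu$ shows that $\cE(g_0,V_\sigma)\ll K^j$. So $\Phi_0\ll\lambda K^j$ by Lemma \ref{sift}(i), and $\Phi(V_{\sigma'})\leq2\Phi_0+2$ by Lemma \ref{local}(i). Apply Lemma \ref{pin} with $B=s=\lambda K^j$ and $n=\lambda^2$. We obtain a function $g_1=g_0*T$, supported on a translate of $3S$, and a law $P_1$, with
\[
\cE(g_1,P_1)\ll K^j/\lambda,\qquad D_{\sigma'}(P_1)\ll\lambda^3K^j.
\]
If $j=5$, take $\lambda=K^6$, so that $\cE(g_1,P_1)=o(1)$, and go to the last step. Otherwise take $\lambda=K$, and take $P_1$ to be $O(K^{j+3})$-dense.

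\emph{The iteration.} Put $r_i=K^{j-i}$. Define $b_1=3$, $b_2=\dots=b_5=11$, and $b_{l+1}=\max(b_l,b_{\lfloor l/2\rfloor}+3)$ for $l\geq5$. Then $b_l\leq11+3\log_2l$. We construct $O(K^{j+b_l})$-dense laws $P_l$, and laws $Q_l$ with $\cE(g_1,Q_l)\ll r_1$, such that $Q_l$ has the $K^{i-1}$-fold convolution of $P_i$ as a factor for each $i\leq l$. Start with $Q_1=P_1$.

By Parseval's identity, $n\mapsto\cE(f,P^{*n})$ is non-decreasing and concave. The stated properties therefore imply that
\begin{equation}\label{persist}
\cE(g_1*Q_l*T,P_i)\ll r_i\qquad\text{whenever }i\leq l\text{ and }\cE(g_1*Q_l,T)\ll r_1 .
\end{equation}
To pass from $l$ to $l'\leq j$, choose $i\leq l$ with $2i+b_i\leq l'$. Put
\[
f=g_1*Q_l,\qquad g=f*P_l,\qquad\lambda=K^{l'-i},\qquad B=\lambda r_i\geq K^{j+b_i}.
\]
Work at a scale at which all the laws $P_1,\dots,P_l$ are dense. Lemma \ref{sift}(i), applied to $P_i$, gives $\Phi_0\ll B$. By \eqref{persist}, Lemma \ref{back} applies with $P=P_l$ and $r=r_l$. Apply Lemma \ref{pin} to the resulting law, with $s=\lambda r_l$ and $n=s/r_{l'}$; note that $B/\lambda\leq s\leq B$. We get laws $T$ and $P_{l'}$ with
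\[
\cE(g,T)\ll r_i,\qquad\cE(g*T,P_{l'})\ll r_{l'} .
\]
Moreover $P_{l'}$ is $O(K^{j+b})$-dense, where $b=\max(b_l,\,l'-2i+2(l'-l))$. We take $Q_{l'}=Q_l*P_l*T*P_{l'}^{*K^{l'-1}}$. Concavity gives $\cE(g_1,Q_{l'})\ll r_1$.

First use $l=i=1$ and $l'=5$, for which $b=11$, and put $P_2=P_3=P_4=P_5$. For $l\geq5$ use $l'=l+1$ and the largest admissible $i$. Then $i+1\leq l/2$, and maximality gives $l'-2i\leq b_{i+1}+1$. So $b\leq b_{l+1}$, as required. At $l=j$ we have $\cE(g_1*Q_j,P_j)\ll1$.

\emph{The last step.} If $j\geq6$, it follows that for some $\eta\gg1$ the set where $|\widehat P_j|\geq\eta$ carries a proportion $\exp(-O(r_1))$ of the mass of $|\widehat g_1|^2$. If $j=5$, the set where $|\widehat P_1|\geq1/2$ carries a proportion $1-o(1)$. Enlarge $\Gamma$ by Lemma \ref{chang}. Let $V$ be the law $V_\sigma$ for the new norm, with $\sigma$ reduced by a further factor $L^9$. Then $|\widehat V|=1-o(1)$ on the set in question. Finally, by Cauchy--Schwarz,
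\[
\|g_1*V\|_2^2\leq\|g_1\|_2^2\,\sup_yV(y-\supp g_1).
\]
Since $V\leq(1+o(1))\nu_\sigma$, the claim follows.
\end{proof}

\section{Gaussian Couplings}\label{s:gauss}

In this section $t$ is large and implied constants are absolute. In particular they do not depend on the dimension $d$. For a map $p:\R^d\to\R^d$ we write $\|Dp\|$ for the Hilbert--Schmidt norm of its derivative.

\begin{lemma}\label{brenier}
Let $\rho$ be a probability measure on $\R^d$ with a smooth positive density and $\KL(\rho\|\gamma)\leq t$. Suppose that for each unit vector $n$, the measure $\rho$ is within $W_2$-distance $\eta$ of the product of a measure on $n^\perp$ and the standard Gaussian on $\R n$. Then there is a map $e$ with $G+e(G)\sim\rho$ and $\E|e(G)|^2\leq2t$. There is also a polynomial map $p$ of degree at most $t^7$ such that
\[
\E|e(G)-p(G)|\ll t^{-2},\qquad\E\|Dp(G)\|^2\ll t^8,\qquad\sup_{|n|=1}\E|\partial_np(G)|^2\ll t^8\eta .
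\]
\end{lemma}

\begin{proof}
By Brenier's theorem \cite{brenier} there is a gradient of a convex function, $x\mapsto x+e(x)$, which carries $\gamma$ to $\rho$. For smooth positive densities on $\R^d$ it is a smooth diffeomorphism \cite{cef}. As in \cite{ce}, a change of variables and an integration by parts give
\[
\KL(\rho\|\gamma)=\E\bigl[\tfrac12|e|^2+\tr De-\log\det(I+De)\bigr].
\]
Since $y-\log(1+y)\gg\min(y^2,|y|)$ for $y>-1$, we get $\E|e|^2\leq2t$ and $\E\|De\|\ll t$. Differentiating along a rotation gives, for independent $G$ and $G'$,
\[
\E|e(G\cos\theta+G'\sin\theta)-e(G)|\leq\theta\,\E\|De\| .
\]
So the Ornstein--Uhlenbeck semigroup at time $t^{-6}$ moves $e$ by $O(t^{-2})$ in $L^1(\gamma)$. Let $p$ be the part of the resulting map of Hermite degree at most $t^7$. The first two bounds follow.

Let $\omega$ be the $W_2$-distance from the given measure on $n^\perp$ to the standard Gaussian there, and let $e^\perp$ be the component of $e$ in $n^\perp$. Then $\|e\|_2\leq\omega+\eta$ and $\|e^\perp\|_2\geq\omega-\eta$. Hence $\E\langle e,n\rangle^2\ll\eta\sqrt t$. Since $e$ is a gradient, so is $p$. Therefore
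\[
\E|\partial_np|^2=\E|\nabla\langle p,n\rangle|^2\leq t^7\,\E\langle e,n\rangle^2.\qedhere
\]
\end{proof}

\begin{definition}
A random vector is \emph{tame} if it has the form $F_\omega(g)$, where $g\sim\gamma$ is independent of $\omega$, and each map $F_\omega$ is $2$-Lipschitz with Gaussian mean zero.
\end{definition}

A tame vector is a sum of two standard Gaussians, an observation which goes back to Eldan and Mikulincer; see \cite{song}. We need to control the effect of this on a polynomial. In what follows we enlarge probability spaces freely, using fresh randomness.

\begin{lemma}\label{tame}
Let $p$ be a polynomial map of degree at most $\ell$, with $\E|\partial_np(G)|^2\leq\kappa$ for all unit $n$. Let $w=F_\omega(g)$ be tame, and let $G$ be independent of $(\omega,g)$. Then there are standard Gaussians $G^\pm$ with $G^++G^-=w$ and
\[
\|p(G^\pm)-p(\pm G)\|_2\leq\ell^2\sqrt{\kappa\,\E|w|^2}.
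\]
\end{lemma}

\begin{proof}
Write $g=B_1$ and $G=W_1$, where $B$ and $W$ are Brownian motions and $\omega,B,W$ are independent. By the Clark--Ocone formula, $w=2\int_0^1A_s\,dB_s$, where $A_s$ is adapted to $(\omega,B)$ and has operator norm at most $1$. Define Brownian motions by
\[
dW^\pm=A\,dB\pm(I-AA^T)^{1/2}dW,
\]
and put $G^\pm=W_1^\pm$. By symmetry it suffices to treat $G^+$. The martingale $W^+-W$ has covariance rate $C_s=2I-2(I-A_sA_s^T)^{1/2}$. This is independent of $W$, and $\E\int\tr C_s\,ds\leq\E|w|^2$.

Let $p_j$ be the part of $p$ of Hermite degree $j$. Then $p_j(W_1)$ is the $j$-fold iterated It\^o integral of the constant tensor $D^jp_j$, and likewise for $W^+$. Replace $W$ by $W^+$ one integrator at a time, beginning with the outermost. The $i$th difference has $i-1$ inner integrators $W$, then $W^+-W$, then $j-i$ outer integrators $W^+$. The inner integral is independent of $C_s$. Contracting one index of $D^jp_j$ with a unit vector $n$ gives a tensor of squared norm $(j-1)!\,\E|\partial_np_j|^2\leq(j-1)!\,\kappa$. So by the It\^o isometry the mean square of this difference is at most
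\[
\kappa\int_0^1\binom{j-1}{i-1}s^{i-1}(1-s)^{j-i}\,\E\tr C_s\,ds\leq\kappa\,\E|w|^2 .
\]
Now sum the norms over $1\leq i\leq j\leq\ell$.
\end{proof}

Write $v\preceq v'$ if $\E\phi(v)\leq\E\phi(v')$ for every convex $\phi$. The next lemma exchanges a vector dominated by a Gaussian for tame ones.

\begin{lemma}\label{convert}
Let $v\preceq G/2$ and $\E|v|^2\leq t^{3/2}$. Let $p$ be a polynomial map with $\E\|Dp(G)\|^2\ll t^8$, and let $G$ be independent of $v$. Then there are a standard Gaussian $G'$ and tame vectors $w_1,w_2,w_3$, with $\E|w_i|^2\ll t^{40}$, such that
\[
\E|G'-G-v-w_1-w_2-w_3|\ll t^{-1},\qquad\E|p(G')-p(G)|\ll t^{-1}.
\]
\end{lemma}

\begin{proof}
Replacing $v$ by its conditional expectation on a fine finite partition, we may assume that $v=v_\iota$, where the index $\iota$ takes finitely many values $i$ with probabilities $q_i>0$.

\emph{A log-concave partition of unity.} As in the entropic coupling of \cite{hst}, we use a soft maximum. For vectors $\theta_i$ and reals $b_i$ let $\phi(y)=\log\sum_iq_ie^{\langle\theta_i,y\rangle-b_i}$, and maximise
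\[
\Psi=\sum_iq_i\Bigl(\langle\theta_i,v_i\rangle-b_i-\frac{|\theta_i|^2}{2t^4}\Bigr)-\E\phi(G).
\]
Put $y=v+G/2$, so that $y\preceq G$. Apply \eqref{gibbs} to the law of $\iota$ given $y$. This gives
\[
\E\phi(G)\geq\E\phi(y)\geq\sum_iq_i(\langle\theta_i,v_i\rangle-b_i)-I(\iota;y),\qquad I(\iota;y)\leq2\,\E|v|^2 .
\]
Also $\Psi$ vanishes at the origin, and for bounded $\theta$ it is coercive in $b$ modulo constants. So the maximum is attained, and there $\sum q_i|\theta_i|^2\ll t^{11/2}$. The functions $P_i(y)=q_ie^{\langle\theta_i,y\rangle-b_i-\phi(y)}$ are log-concave and sum to $1$. Stationarity says that $P_i\gamma/q_i$ is a probability measure with barycentre $v_i-t^{-4}\theta_i$.

\emph{A flow.} We recall the heat flow map of Kim and Milman \cite{kimmilman}. Let $P\gamma$ be a probability measure, where $\log P$ is smooth and concave with bounded derivatives. Let $P^s$ be the Ornstein--Uhlenbeck evolute of $P$, which is log-concave by Pr\'ekopa's theorem. The measures $P^s\gamma$ are transported by $\dot y=-\nabla\log P^s(y)$. Running this flow backwards from $s=\infty$ gives a $C^1$ contraction $F$ which carries $\gamma$ to $P\gamma$. Since the Fisher information of $P^s$ decays like $e^{-2s}$,
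\begin{equation}\label{move}
\E|F(G)-G|^2\leq\int|\nabla\log P|^2P\,d\gamma .
\end{equation}

Let $F_i$ be the map for $P_i/q_i$. If $g\sim\gamma$ is independent of $\iota$, then $F_\iota(g)\sim\gamma$, and $\E|F_\iota(g)-g|^2\ll t^6$. We have $\nabla P_i^s=e^{-s}\sum_j(P_iP_j)^s(\theta_i-\theta_j)$. So for any matrix $M$,
\[
\sum_i|M\nabla P_i^s|\leq2e^{-s}\sum_iP_i^s|M\theta_i| .
\]
Let $n_i$ be a unit vector parallel to $\theta_i$. Integrating along the flow and using Cauchy--Schwarz, we find for any $C^1$ map $f$ that
\begin{equation}\label{delta}
\E|f(F_\iota(g))-f(g)|\ll t^3\Delta(f)^{1/2},\qquad\Delta(f)=\int_0^\infty e^{-s}\sum_i\int|\partial_{n_i}f|^2P_i^s\,d\gamma\,ds .
\end{equation}

\emph{An energy decrement.} Define a random contraction $R$ as follows. Choose $s$ with density $e^{-s}$ and $i$ with probability $q_i$. Choose $\xi$ from the law of $\langle y,n_i\rangle$ under $P_i^s\gamma/q_i$. Let $R$ be orthogonal projection to the hyperplane $\langle y,n_i\rangle=\xi$, followed by the heat flow map for the conditional measure on that hyperplane.

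For an independent $g\sim\gamma$ we have $R(g)\sim\gamma$, and \eqref{move} gives $\E|R(g)-g|^2\ll t^6$. The derivative of $R$ is a contraction with range in $n_i^\perp$. Hence
\[
\E\|D(f\circ R)(g)\|^2\leq\E\|Df(g)\|^2-\Delta(f).
\]
Take independent copies $R_1,R_2,\dots$ of $R$. For some $0\leq n\leq t^{16}$, the map $\Theta=R_1\circ\dots\circ R_n$ then satisfies $\E\Delta(p\circ\Theta)\ll t^{-8}$. Also $\Theta(g)\sim\gamma$ and $\|\Theta(g)-g\|_2\ll t^{19}$.

Realise $G$ as $\Theta(g)$, with $\Theta,g,\iota$ independent. Put $g'=F_\iota(g)$ and $G'=\Theta(g')$. Since $g'$ is a standard Gaussian independent of $\Theta$, so is $G'$ a standard Gaussian. By \eqref{delta}, applied to $p\circ\Theta$, we have $\E|p(G')-p(G)|\ll t^{-1}$. Finally,
\[
G'-G=(F_\iota(g)-g)+(\Theta(g')-g')-(\Theta(g)-g).
\]
Centre the first bracket given $\iota$, and the other two given $\Theta$. This produces three tame vectors. The last two conditional means cancel, and the first is $v-t^{-4}\theta_\iota$.
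\end{proof}

\section{The Extremal Frame}\label{s:frame}

Fix $A\subset[N]$ with $|A|\geq e^{-L}N$. Put
\[
a=\tfrac1{1000},\qquad t=L^{2a},\qquad\Sigma=\{L^{-j/20}:1\leq j\leq J\},\qquad\delta=\min\Sigma .
\]
Here $J$ is a large absolute constant, fixed in Lemma \ref{ball}.

\begin{definition}
A \emph{frame} consists of a translate $\Lambda$ of a full-rank lattice $\Lambda_0$ in a Euclidean space of dimension $d$, a point $c$ of that space, and an affine map $\pi:\Lambda\to\Z$. We require that distinct points with the same image under $\pi$ are at distance at least $1$. Put $A'=\pi^{-1}(A)$, and let $\beta$ be the probability measure on $\Lambda$ proportional to $e^{-|x-c|^2/2}$.
\end{definition}

Let $\mu$ be a probability measure on $A'$ with $D=\KL(\mu\|\beta)$ finite. Let $X\sim\mu$, and let $Y_\sigma=X+\sigma G$ with $G$ independent. For a noisy observation $W$ of $X$, write $D[W]$ for the relative entropy of its law with respect to the law it has when $X\sim\beta$. By the chain rule, $D-D[W]$ is the mean of $\KL(\mu_W\|\beta_W)$, where the subscript denotes conditioning on $W$. Define
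\[
\cF=D+\frac1J\sum_{\sigma\in\Sigma}\bigl(D-D[Y_\sigma]\bigr)+L^{a-1}\log^+(N\covol\Lambda_0)+L^{-a/2}d\ \geq0 .
\]

Choose a frame and a finitely supported $\mu$ for which $\cF$ is within $e^{-L}$ of its infimum. Finite support can be arranged because $D[Y_\sigma]$ is convex in $\mu$: splitting $\mu$ along an event raises the mean of $\cF$ by at most twice the entropy of that event. By compactness, we may also assume that $\mu$ minimises $\cF$ among the measures on its support, in the chosen frame. We fix this choice for the rest of the paper.

\begin{proposition}\label{frame}
\begin{enumerate}[(i)]
\item We have $D\ll L$ and $d\ll L^{1+a/2}$. Each fibre of $\pi$ has $\beta$-measure at most $N^{-1}\exp(O(L^{2-a}))$.
\item The sum over $\Lambda$ of any Gaussian density with covariance at least $L^{-O(1)}I$ is $(1+O(e^{-L}))/\covol\Lambda_0$.
\item We have $D[Y_\delta]\leq t/2$.
\item Let $\sigma\in\Sigma$, and let $f_\sigma$ be the density of $Y_\sigma$ with respect to the law of $c+\sqrt{1+\sigma^2}\,G$. Then $\E(\partial_n\log f_\sigma(Y_\sigma))^2\ll L^{a-1}\sigma^{-2}$ for each unit vector $n$.
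\item Let $\sigma\in\Sigma$, and let $\Gamma$ be a finite set of characters of $\Lambda_0$, extended affinely to $\Lambda$. Put $Z=(\chi(X)+\sigma G_\chi \bmod 1)_{\chi\in\Gamma}$, with independent real standard Gaussians $G_\chi$. Then $D[Y_\sigma,Z]-D[Y_\sigma]\ll|\Gamma|L^{-a/2}$.
\item We have $\E e^{\langle\theta,X-c\rangle}\leq2e^{|\theta|^2}$ for all $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The frame $\Lambda=N^{-1}\Z$, $c=0$, $\pi(x)=Nx$, with $\mu$ equal to $\beta$ conditioned on $A'$, has $\cF\ll L$. This gives the bounds on $D$ and $d$, and $N\covol\Lambda_0\leq\exp(O(L^{2-a}))$.

We use three moves. Each makes an observation $W$ of $X$ and passes to a frame whose measures correspond to $\beta_W$ and $\mu_W$.

\emph{Slicing.} For a primitive vector $\xi$ of the dual lattice, observe $\langle\xi,X\rangle$ and restrict to that hyperplane. This lowers $d$ by one and multiplies the covolume by $|\xi|$.

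\emph{Stretching.} For a symmetric matrix $M\geq I$, observe $(M^2-I)^{1/2}X+G$ and replace $\Lambda$ by $M\Lambda$. This multiplies the covolume by $\det M$.

\emph{Extending.} Observe $(\chi(X)+G_\chi\bmod1)_{\chi\in\Gamma}$. Pass to the set of $(x,\theta)\in\Lambda\times\R^\Gamma$ with $\theta_\chi\equiv\chi(x)\bmod1$ for all $\chi$, mapped to $\pi(x)$. The new coordinates of the centre are a real lift of the observation. This raises $d$ by $|\Gamma|$ and preserves the covolume.

In each case the mean of the new $D$ is $D-D[W]$. Moreover $W$ and the new $Y_\sigma$ are together at least as informative as the old $Y_\sigma$. So no relative entropy term of $\cF$ increases on average. By near-minimality, none can decrease on average by more than $J$ times the increase in the last two terms, up to an error $O(e^{-L})$.

Slicing shows that every non-zero dual vector is longer than $e^{\sqrt L}$. Poisson summation then gives (ii). In particular, when $X\sim\beta$, the densities of the linear observations used below agree with those for $X=c+G$, up to a factor $1+O(e^{-L})$. The sum of $e^{-|x-c|^2/2}$ over a $1$-separated set is $\exp(O(d\log(d+2)))$, so (ii) also completes (i).

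Stretching by $M=\sqrt{1+\delta^{-2}}\,I$ gives $D[Y_\delta]\ll L^{a-1}d\log L+e^{-L}$, which proves (iii). Extending proves (v).

For (iv), stretch by $\sqrt2$ along $n$. The new $Y_\sigma$ is equivalent to the old one together with $Z=\langle X,n\rangle+\sigma G'$. So the relative entropy between the laws of $Z$ given $Y_\sigma$, under $\mu$ and under $\beta$, has mean $O(L^{a-1})$. The second law is Gaussian with variance at most $2\sigma^2$, up to a factor $1+O(e^{-L})$. The mean of the first differs from that of this Gaussian by $\sigma^2\partial_n\log f_\sigma(Y_\sigma)$, as one sees by differentiating the density of $Y_\sigma$. Now apply \eqref{gibbs} to a linear function.

For (vi), let $\mu'$ be a probability measure on $\supp\mu$, with mean $c+v$. The first variation of $\cF$ at $\mu$ vanishes in the direction $\mu'-\mu$. Since $\cF$ is $2D$ minus a convex function of $\mu$, we get $\cF(\mu')\leq\cF(\mu)+2\KL(\mu'\|\mu)$. Now move the centre to $c+v$. By (ii), up to errors $O(e^{-L})$, this lowers $D$ by $|v|^2/2$ and each $D[Y_\sigma]$ by $|v|^2/(2+2\sigma^2)$. Near-minimality gives $|v|^2\leq4\KL(\mu'\|\mu)+O(e^{-L})$. Taking $\mu'$ proportional to $e^{\langle\theta,x\rangle}\mu$ proves (vi).
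\end{proof}

If $d=0$, then (i) gives $N\leq\exp(O(L^{2-a}))$, and Theorem \ref{centre} is trivial. So we assume that $d\geq1$. We record three consequences of the proposition.

Let $\sigma\in\Sigma$. By (ii), (iii), the chain rule and Talagrand's inequality, we may write
\begin{equation}\label{denoise}
Y_\delta=c+\frac{1+\delta^2}{1+\sigma^2}(Y_\sigma-c)+s_\sigma G+O_{L^2}(\sigma\sqrt t).
\end{equation}
Here $G$ is independent of $Y_\sigma$, and $s_\sigma\leq\sigma$ is the conditional standard deviation of each coordinate of $Y_\delta$ given $Y_\sigma$ when $X$ is Gaussian.

\begin{lemma}\label{model}
There are a polynomial map $p$ and a coupling of $X$ with $G$ such that
\[
\E|X-c-G|^2\ll t,\qquad\E|X-c-G-p(G)|\ll t^{-2}.
\]
Moreover $\deg p\leq t^7$, $\E\|Dp(G)\|^2\ll t^8$, and $\E|\partial_np(G)|^2\leq L^{-1/5}$ for all unit $n$.
\end{lemma}

\begin{proof}
Let $\rho_\sigma$ be the law of $(Y_\sigma-c)/\sqrt{1+\sigma^2}$, and take $\sigma=L^{-1/4}$. Apply the Gaussian logarithmic Sobolev inequality and Talagrand's inequality on each line parallel to $n$. By (iv), $\rho_\sigma$ is within $W_2$-distance $O(L^{-1/4}\sqrt t)$ of a product measure which is standard Gaussian along $n$.

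The Ornstein--Uhlenbeck semigroup preserves such products and contracts $W_2$. By \eqref{denoise}, $\rho_\delta$ is within $O(L^{-1/4}\sqrt t)$ of an evolute of $\rho_\sigma$. So Lemma \ref{brenier} applies to $\rho_\delta$ with $\eta\ll L^{-1/4}\sqrt t$. Replacing $\rho_\delta$ by the law of $X-c$ costs $O(\delta L)$ in $L^2$, which is negligible.
\end{proof}

\begin{lemma}\label{shift}
Let $\delta L^2\leq r\leq L^{-a}$ and $|v|\leq r$. There is a coupling $(X,X')$ of $\mu$ with itself such that $|X'-X-v|\leq rL^{-1/10}$ with high probability, uniformly in $r$ and $v$.
\end{lemma}

\begin{proof}
Choose $\sigma\in\Sigma$ between $rL^{-1/4}$ and $rL^{-1/5}$. By (iv), the total variation distance between $Y_\sigma$ and $Y_\sigma+v$ is $O(r+rL^{(a-1)/2}/\sigma)=o(1)$. So we can couple two copies of $Y_\sigma$ to differ by $v$ with high probability. Use \eqref{denoise} for both, with the same $G$, and then sample $X$ and $X'$ given the two copies of $Y_\delta$. Markov's inequality completes the proof, since $r\sigma^2+\sigma\sqrt t+\delta L=o(rL^{-1/10})$.
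\end{proof}

\begin{lemma}\label{ball}
There are absolute constants $k$, $q$ and $J$ for which the following holds. If $X_1,\dots,X_q$ are independent with law $\mu$, then with high probability there is a point $z_*$ with
\[
|z_*-k(X_1+\dots+X_q)|\leq L^{-1/2},\qquad z_*+\{h\in\Lambda_0:|h|\leq\delta L^3\}\subset kqA'.
\]
\end{lemma}

\begin{proof}
Take $k$ and $C$ from Proposition \ref{bog}, with $\eps=a/4$. Put
\[
u_i=L^{1.1-(i-1)a/7},\qquad\sigma_i=L^{-5-(i-1)(C+14)},\qquad r_i=\sigma_iL^{-C-9}.
\]
Let $q-1$ be the first index $i$ with $u_i<L^{a/6}$. Fix $J$ so that $\delta L^3\leq r_q$. Let $Y_i=X_i+\sigma_iG_i$, and let $\beta_i$ be $\beta$ conditioned on this observation. It is a discrete Gaussian of width $(1+o(1))\sigma_i$, whose centre is with high probability within $\sigma_i$ of $Y_i$.

We construct $\Gamma_i$ and $z_i$ in turn. Let $S_i$ be the set of points within $\sigma_iL^4$ of $Y_i$ which lie in $A'$ if $i=1$, and in $A'+B(\Gamma_{i-1},2\sigma_iL^4)$ if $i>1$. We claim that with high probability
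\begin{equation}\label{mass}
\beta_i(S_i)\geq3e^{-u_i}\quad(i<q),\qquad\beta_q(S_q)\geq0.9 .
\end{equation}

Suppose this holds for a given $i<q$. Shifts of length at most $\sigma_iL^{-5}$ change $\beta_i$ by a factor $1+o(1)$ on $S_i$. So the smooth measure $\beta_i*\nu_{\sigma_iL^{-9}}$ gives $S_i$ mass at least $e^{-u_i}$. Proposition \ref{bog} then gives
\begin{equation}\label{contain}
kS_i\supset z_i+B(\Gamma_i,r_i),\qquad|\Gamma_i|\leq u_iL^{a/4}.
\end{equation}
For $i=q$, let $b\in\Lambda+\Lambda$ be within $\sigma_q/10$ of twice the centre of $\beta_q$. By Proposition \ref{frame}(ii), the reflection $x\mapsto b-x$ moves $\beta_q$ by at most $0.1$ in total variation, so $b\in2S_q$. The same part shows that $\Lambda$ meets every ball of radius $\sigma_q/20$. So \eqref{contain} holds with $\Gamma_q=\emptyset$.

To prove \eqref{mass} for $i=1$, use $D\ll L$, Markov's inequality and \eqref{gibbs}. Now let $i>1$, and note that $\Gamma_{i-1}$ is independent of $X_i$. Form the observation $Z$ of $X_i$ as in Proposition \ref{frame}(v), and sample $x$ from $\beta$ conditioned on $(Y_i,Z)$. Consider the event
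\[
|x-Y_i|+\sum_{\chi\in\Gamma_{i-1}}\|\chi(x)-Z_\chi\|_{\R/\Z}>\sigma_iL^4 .
\]
If $X_i$ had law $\beta$, its probability would be at most $e^{-L^2}$. Since $D\ll L$, its actual probability is $o(1)$. The same is true with $X_i$ in place of $x$, so $x\in S_i$ with high probability. By (v) and data processing, the law of $x$ given $Y_i$ has, with high probability, relative entropy at most $u_{i-1}L^{-a/5}$ with respect to $\beta_i$. Now \eqref{mass} follows from \eqref{gibbs} if $i<q$, and from Pinsker's inequality if $i=q$.

Finally, $kS_i\subset kA'+B(\Gamma_{i-1},r_{i-1})$ for $i>1$. By induction, $ikA'$ contains $z_1+\dots+z_i+B(\Gamma_i,r_i)$. Also $|z_i-kX_i|\ll\sigma_iL^4\leq1/L$ with high probability. Take $z_*=z_1+\dots+z_q$.
\end{proof}

\section{Density bounds for solution-free sets}\label{s:proof}

We use the following form of Talagrand's comparison theorem, proved by van Handel \cite[Theorem 1.1]{vh}. If $v$ is centred and $\mathbb P(|\langle v,n\rangle|>y)\leq2e^{-y^2/2}$ for all unit $n$ and all $y\geq0$, then $v\preceq C_0G$, where $C_0$ is absolute.

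\begin{proof}[Proof of Theorem \ref{centre}]
We may assume that $L$ is large. Let $\bar x=\E X$. By Proposition \ref{frame}(ii) there is $z_0\in\Lambda$ with $|z_0-\bar x|\leq\delta$, and we put $z=\pi(z_0)$. Let $m_0$ be large in terms of $k$, $q$ and $J$. It suffices to treat $m_0\leq m<2m_0$, since representations of $m_0z$ can then be appended.

\emph{The initial coupling.} We arrange $m$ standard Gaussians in independent groups, each with sum zero. There are $q$ special groups, the $i$th consisting of $k$ copies of $G_i$ and $k$ copies of $-G_i$. If $m$ is odd, there is one triple with pairwise correlation $-1/2$. The remaining groups are pairs $(G,-G)$. Attach to each Gaussian a point of law $\mu$, using the coupling of Lemma \ref{model}. We attach the same point $X_i$ to all $k$ copies of $G_i$. Let $z_*$ be given by Lemma \ref{ball}, and put $\zeta=z_*-k(X_1+\dots+X_q)$.

Divide the groups into two teams, each with at least $m/5$ pairs, and put the special groups in the first team. Let $S$ be the sum of $X-\bar x$ over the points of the first team. It is centred. Since the Gaussians sum to zero, $\E|S|^2\ll_mt$. By Proposition \ref{frame}(vi) and the independence of the groups, $S$ is subgaussian with constant $O(\sqrt{m+k^2q})=O(\sqrt m)$, the implied constant being independent of $m$. The comparison theorem therefore gives an integer $n=O(\sqrt m)$ such that $v=-S/n$ satisfies $v\preceq G/2$. We take $m_0$ so large that $4n+J\leq m/5$.

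\emph{Cancelling $S$.} We now modify $4n+J$ pairs of the second team, each once. In each of $n$ pairs, apply Lemma \ref{convert} to $v$ and to one member of the pair. This produces $3n$ tame vectors $w$ in all. For each of them, apply Lemma \ref{tame} to $-w$ and an unused pair. The independence required by both lemmas holds, because an unused pair is independent of the first team and of everything constructed so far. In Lemma \ref{tame} the value of $p$ changes in $L^2$ by
\[
O\bigl(t^{14}\,L^{-1/10}\,t^{20}\bigr)=O(t^{-1}).
\]
Attach new points of law $\mu$ to the new Gaussians, again by Lemma \ref{model}. The Gaussians have changed in total by $-S+O_{L^1}(t^{-1})$, and each value of $p$ by $O_{L^1}(t^{-1})$. So the sum of the points of the second team has changed by $-S+O_{L^1}(t^{-1})$.

Let $E$ be the sum of this change and $S+\zeta$. With high probability $|E|\leq t^{-1/2}=L^{-a}$. Take a point from an unused pair; it is independent of $E$. Conditionally on $E$, resample it using Lemma \ref{shift} with $v=-E$, and leave it alone if $|E|$ exceeds the current bound. The new point has law $\mu$. With high probability the bound on the updated $E$ improves by a factor $L^{-1/10}$. After at most $J$ such steps, $|E|\leq\delta L^2$ with high probability.

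In the same way, modify pairs of the first team so as to cancel the \emph{original} sum of $X-\bar x$ over the second team. The two constructions read only the original variables and their own fresh randomness, and they alter different points. So we may perform both. We obtain $m$ points $X^{(1)},\dots,X^{(m)}$, each of law $\mu$, in which the special groups are unaltered. With high probability,
\[
\bigl|X^{(1)}+\dots+X^{(m)}+\zeta-m\bar x\bigr|\leq2\delta L^2 .
\]

\emph{The exact solution.} Delete the $k$ copies of each of $X_1,\dots,X_q$, and let $\Omega$ be the sum of the remaining $m-kq$ points. With high probability $mz_0-\Omega-z_*$ is a vector of $\Lambda_0$ of length at most $\delta L^3$. By Lemma \ref{ball}, we then have $mz_0-\Omega\in kqA'$. Applying $\pi$ gives a representation of $mz$ as a sum of $m$ elements of $A$, which includes the images of all the remaining points.

Let $U_m$ be the set of elements of $A$ occurring in such representations. We have shown that $\mu(\pi^{-1}U_m)\geq1/2$. Since $D\ll L$, we get $\beta(\pi^{-1}U_m)\geq e^{-O(L)}$. Proposition \ref{frame}(i) now gives $|U_m|\geq N\exp(-O(L^{2-a}))$.
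\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L=1+\log(N/|A|)$, and suppose that $N\exp(-CL^{2-a})>1$. Group the variables of \eqref{linear} according to their coefficients. By Theorem \ref{centre}, each group can be filled with elements of $A$ which have average $z$ and are not all equal. Since the coefficients sum to zero, this is a non-constant solution. Hence $CL^{2-a}\geq\log N$. It remains to note that $1/(2-a)>\frac12+\frac1{4000}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $|A|=\alpha N^2$, with $N$ large. The difference $F(\mathbf x)-F(\mathbf y)$ is a non-degenerate bilinear form in $\mathbf x-\mathbf y$ and $\mathbf x+\mathbf y$. The equation $u_1v_1+u_2v_2=0$ has $O(M^2\log M)$ integer solutions of size at most $M$. So $F(\mathbf x)=F(\mathbf y)$ has $O_F(N^2\log N)$ solutions with $\mathbf x,\mathbf y\in[N]^2$. By Cauchy--Schwarz, $F(A)$ has density $\gg_F\alpha^2/\log N$ in an interval of length $\asymp_FN^2$.

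Suppose that $\alpha\geq\exp(-c(\log N)^{1/(2-a)})$, with $c$ small. Apply Theorem \ref{centre} to a translate of $F(A)$. We obtain $z$ such that, for each $m\geq m_0$, more than $N$ values in $F(A)$ occur in representations of $mz$. A line contains at most $N$ points of $[N]^2$.

Split one group of equal coefficients into three parts, each of size at least $m_0$. We can choose three non-collinear points of $A$, one for each part, whose values occur in representations of the corresponding lengths. Complete these three representations, and fill each other group with points whose values have average $z$. This is a non-collinear solution, and the theorem follows.
\end{proof}

\end{document}
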